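# Polynomial time knot polynomials at every loop order

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that every loop order of the Kontsevich integral is computable in polynomial time and satisfies a genus bound, and that the two-loop order is exactly the invariant $\theta$ of Bar-Natan and van der Veen. Each further order gives a strictly stronger invariant. Under the exponential time hypothesis the exponent of our algorithm is optimal up to a logarithmic factor.

## 1 Introduction

In [BV1] Bar-Natan and van der Veen constructed a strong knot polynomial $\rho_1$ that is computable in polynomial time. They later extended it to all orders for $sl_2$ [BV2], simplified it [BV3], and found a stronger two-variable polynomial $\theta$ [BV4], which recovers $\rho_1$ [Mu]. They expected $\theta$ to be the two-loop part of the Kontsevich integral. We prove this, and show that all the higher loop parts are computable in polynomial time as well.

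We begin with a short definition of the invariants and the statements. Section 2 gives the algorithm and the genus bound, both from a single Gaussian formula. Section 3 shows that each loop adds strength and cost. In Section 4 we study $\theta$ on diagrams made of bands, and in Section 5 we identify it.

### 1.1 The knot invariants

We work with rational unitrivalent diagrams modulo AS and IHX, and set every diagram with a legless component to zero. The symmetrized Kontsevich integral of a $0$-framed knot $K$ is $\exp(Z_1+Z_2+\cdots)$, where $Z_\ell$ consists of connected diagrams with first Betti number $\ell$. The term $Z_1$ is equivalent to the Alexander polynomial, normalized by $\Delta(t)=\Delta(t^{-1})$ and $\Delta(1)=1$.

Let $\Gamma$ be a connected trivalent graph with oriented edges, and let $\psi$ be a power series in variables $x_e$, one for each edge. Define $\Gamma(\psi)$ by reading $x_e^k$ as $k$ legs on the left of $e$. It vanishes if $\psi$ is a multiple of a *vertex relation*, the signed sum of the variables at a vertex. Throughout, $t=e^x$ and $u=t-2+t^{-1}$.

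The weight system of a simple Lie algebra $\mathfrak g$ sends $\Gamma(\psi)$ to $\sum_y w_y(\psi(y)-\psi(0))$. Here $y$ assigns a root or $0$ to each edge, and $w_y$ is the contraction of the structure constants on the corresponding weight spaces. Write $Z_\ell^{\mathfrak g}$ for the image of $Z_\ell$.

**Theorem 1.** *Let $\ell\ge2$, and let $K$ have genus $g$ and a diagram with $n$ crossings. Consider expressions*
$$Z_\ell(K)=\sum_\Gamma\Gamma\Big(p_\Gamma\Big/\prod_e\Delta(t_e)\Big),\qquad p_\Gamma\in\mathbb Q[t_e^{\pm1}],\tag{1}$$
*where $\Gamma$ runs over the connected trivalent graphs with $\ell$ loops.*

1. *Such an expression can be computed in time $f(\ell)n^{O(\ell)}$, with $f$ computable. In particular, for every $\mathfrak g$ and $\ell$ the Laurent polynomial $Z_\ell^{\mathfrak g}\prod_{\alpha>0}\Delta(e^\alpha)^{3\ell-3}$ is a knot invariant computable in **polynomial time**.*
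2. *There is such an expression in which every exponent of every $t_e$ in $p_\Gamma$ lies in $[-g,g]$.*

Let $\Gamma_\theta$ be the theta graph with its three edges oriented alike, and write $Z_2=\Gamma_\theta(\psi)$ with $\psi(0)=0$. Ohtsuki's *two-loop polynomial* [O1] is
$$\Theta_K(t_1,t_2,t_3)=\Delta(t_1)\Delta(t_2)\Delta(t_3)\sum_{\sigma\in S_3,\ \varepsilon=\pm1}\psi(\varepsilon x_{\sigma(1)},\varepsilon x_{\sigma(2)},\varepsilon x_{\sigma(3)}),\qquad t_1t_2t_3=1.$$
Given $\Delta$, it is equivalent to $Z_2$. The definition of $\theta$ is recalled in Section 4.

**Theorem 2.** *For every knot, $\theta(T_1,T_2)=\Theta_K(T_1,T_2,T_1^{-1}T_2^{-1})$.*

It follows that $\theta$ has the hexagonal symmetry conjectured in [BV4]. Since $\Gamma_\theta$ survives only with an even number of legs, hence in odd degree, $\theta$ is unchanged by reversal and changes sign under mirror image. In the other direction, the integrality of $\theta$ [BV4] shows that $\Theta_K$ has integer coefficients, as Rozansky suggested (see [O1]).

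**Theorem 3.**

1. *For every $\ell\ge3$ there are two knots with the same $Z_1,\dots,Z_{\ell-1}$ and the same $Z_\ell^{sl_2}$, but different $Z_\ell^{sl_3}$. In particular they have the same $\Delta$ and $\theta$.*
2. *Unless the exponential time hypothesis fails, $Z_\ell^{sl_3}$ cannot be computed in time $f(\ell)n^{o(\ell/\log\ell)}$ for any computable $f$, even when $\Delta=1$.*

The existence of (1) was conjectured by Rozansky [R] and proved by Kricker [Kr]; see also [GK]. Our algorithm makes Kricker's construction effective. For $\ell=2$ the genus bound is due to Ohtsuki [O2] and is attained by torus knots. López Neumann and van der Veen [LV] noted that no bound was known for more loops. Yamaguchi [Y] then proved that the values of $Z_\ell$ on knots of bounded genus and fixed $\Delta$ span a finite dimensional space, and part 2 of Theorem 1 makes this explicit.

Testing an invariant on null claspers is an idea of Garoufalidis and Rozansky [GR]. The language of flows is from [BV3], and growth under twisting was studied for $\rho_1$ by Boninger [Bo].

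### 1.2 Example: Trefoil

For the positive trefoil, Theorem 2 and the table in [O1] give
$$\theta=\sum_i(t_i^2+t_i^{-2})-\sum_{i\ne j}t_i/t_j,\qquad (t_1,t_2,t_3)=(T_1,T_2,T_1^{-1}T_2^{-1}).$$
At $(t,1,t^{-1})$ this becomes $u\,(t+t^{-1})$, which is $-u$ times the value of $\rho_1$ computed in [BV1].

## 2 Surgery diagrams: One Gaussian for all loops

A *surgery presentation* of $K$ consists of an unknot $O$ with spanning disc $D$ and a framed link $L$ in its complement. Each component of $L$ has linking number zero with $O$, and surgery on $L$ turns $(S^3,O)$ into $(S^3,K)$.

Cut $L$ where it meets $D$, and cut each component missing $D$ at one point. Traverse each component from some arc. The *height* $m(a)$ of an arc $a$ is the signed number of intersections with $D$ passed before reaching it.

Draw $O$ as a small circle around parallel strands. Take the Kontsevich integral of the rest of the diagram, with an extra copy of the value of the unknot on each component of $L$. It is group-like. So its symmetrization is the exponential of a strut term, given by a constant symmetric matrix $\Lambda$, plus a series $Y$ of connected diagrams having trivalent vertices. Call the leg labels $\xi_a$.

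We use the following formula of Kricker [Kr, GK], in the form reviewed in [Y, §4.1]. Insert $t^{\pm1}$ at the points of $L\cap D$, join the arcs, and symmetrize on each component. The result is the exponential of a strut term with matrix $W(t)$, where $\det W=\pm\Delta$, plus a remainder. Glue the legs of the exponential of the remainder in pairs in all ways, using $-W^{-1}$. For $\ell\ge2$, the connected $\ell$-loop part of the result is $Z_\ell(K)$. The usual normalizing factors have no legs and drop out.

We now move all dependence on $t$ into one matrix. Let $N=\operatorname{diag}(t^{m(a)})$, let $C$ be the incidence matrix of arcs and components, and put
$$M=\begin{pmatrix}\Lambda&-N^{-1}&0\\-N&0&C\\0&C^T&0\end{pmatrix}.$$
Its three blocks of indices are $\xi_a,\eta_a,\zeta_c$, for arcs $a$ and components $c$. For each $c$, write the non-linear part of $\log\prod_{a\in c}e^{\eta_a}$ as a series of trees with root $\zeta_c$. Let $Y^+$ be $Y$ plus all these series. It does not involve $t$.

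**Lemma 1.** *We have $\det M=\pm\Delta$. For $\ell\ge2$, $Z_\ell(K)$ is the connected $\ell$-loop part of the sum of all gluings of the legs of $\exp Y^+$ in pairs, using $-M^{-1}$.*

*Proof.* Sliding the inserted powers of $t$ along a component cancels them and labels each leg on the arc $a$ by $t^{m(a)}$. After symmetrization, joining arcs amounts to gluing all their legs to the leaves of forests of Baker–Campbell–Hausdorff trees [BGRT].

Put $P=N^{-1}C$ and $P^*=C^TN$. The linear terms of the trees give $W=P^*\Lambda P$, so $\det M=\pm\det W$ by taking the Schur complement.

In a final diagram, the legs of the terms of $Y^+$ are joined by chains of struts $\Lambda$, linear terms, and at most one copy of $-W^{-1}$. With $G=PW^{-1}P^*$, the sums over these chains form the matrix
$$\begin{pmatrix}-G&(1-G\Lambda)N^{-1}&-PW^{-1}\\N(1-\Lambda G)&N(\Lambda-\Lambda G\Lambda)N^{-1}&-N\Lambda PW^{-1}\\-W^{-1}P^*&-W^{-1}P^*\Lambda N^{-1}&-W^{-1}\end{pmatrix}.$$
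Multiplying by $M$ gives $-I$. □

*Proof of Theorem 1.* In Lemma 1, each edge of a resulting trivalent graph is either internal to a term of $Y^+$, with label $1=\Delta/\Delta$, or is labelled by a single entry of $-M^{-1}$. This gives (1).

Part 2) Choose $g$ disjoint curves on a genus $g$ Seifert surface whose complement in the surface is connected. Surger $S^3$ along them with the surface framing. In the new manifold the surface compresses to a disc $D$. Each of the $g$ dual curves meets $D$ twice, with opposite signs, and surgery on these curves restores $(S^3,K)$.

By the Lickorish–Wallace theorem, the new manifold is obtained from $S^3$ by surgery on a link missing a ball around $D$. Together with the dual curves, this link is a surgery presentation of $K$. Exactly $g$ of its arcs have height $1$ and the others have height $0$.

So $M$ has $g$ entries $-t$ and $g$ entries $-t^{-1}$, and its other entries are constant. Every minor of $M$ therefore has exponents in $[-g,g]$. This applies to $\Delta$ and to the entries of $\Delta M^{-1}$.

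Part 1) Draw the diagram as a polygonal path $p(s)$ on an integer grid of polynomial size, with both ends on the outer face. The space curve $(p(s),-s)$, extended by vertical rays, is unknotted, and $K$ arises from it by crossing changes. Each change is a $\pm1$ surgery on a thin vertical rectangle around the two strands, placed so that they cross it in opposite directions.

The piecewise linear homeomorphism $(v,-s)\mapsto(v-p(s),-s)$ straightens the unknot to the vertical axis. It takes each rectangle to a polygon with polynomially many sides. A generic projection now gives a surgery presentation, sliced into $r=n^{O(1)}$ elementary tangles on at most $r$ strands.

A trivalent graph with $\ell$ loops has $2\ell-2$ vertices, and a connected diagram with $v$ trivalent vertices has degree at most $v+1$. So we need $Y^+$ only up to degree $2\ell-1$. Fix a rational even associator up to that degree.

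In degree $d$, at most $d$ slices contribute nontrivially to any term. Hence the Kontsevich integral has at most $f(\ell)r^{O(d)}$ terms of degree $d$, with denominators bounded in terms of $\ell$. Each term touches at most $2d$ arcs, so symmetrizing it and taking its connected part takes time $f(\ell)r^{O(1)}$. The same bounds hold for the trees.

The adjugate of $M$ is computable in polynomial time, and its entries have degree $r^{O(1)}$. Each gluing uses terms of total degree $O(\ell)$, so there are $f(\ell)r^{O(\ell)}$ gluings. Each multiplies $3\ell-3$ polynomials in distinct variables. The total time is $f(\ell)r^{O(\ell)}$. Applying a weight system is then a fixed finite sum of substitutions. □

## 3 Claspers and the cost of a loop

We recall two standard tools.

First, let $Z^w(K)$ be the logarithm of the wheeled Kontsevich integral of $K$, minus that of the unknot. By the wheeling theorem [BLT] it is additive under connected sum. Gluing in a wheel lowers the Euler characteristic by at least two. So for $\ell\geq 2$ the difference $Z^w_\ell-Z_\ell$ depends only on $Z_1,\dots,Z_{\ell-2}$, and $Z_2^w=Z_2$. The term $Z_1^w$ is the wheel labelled $-\frac12\log\Delta(e^x)$.

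Second, there is the *clasper formula* [GR]; see also [Mo]. Take $k$ disjoint Y-claspers whose leaves have linking number zero with $K$, and form the alternating sum of $Z^w$ over the $2^k$ surgeries. All its terms have at least $k/2+1$ loops. Those with exactly $k/2+1$ loops are, up to an overall sign, the connected graphs obtained by pairing the $3k$ leaves in all ways, with each pair labelled by its equivariant linking number. The same holds for $\sum_\ell Z_\ell$.

Suppose the leaves are meridians of the bands of a Seifert surface with Seifert matrix $V$, and the claspers avoid the surface. Then the equivariant linking numbers are the entries of
$$(1-t)(tV-V^T)^{-1},\tag{2}$$
up to conventions for the sign and for $t^{\pm1}$ [PY]. Winding an edge of a clasper around $K$ multiplies the corresponding linking numbers by $t^{\pm1}$.

*Proof of Theorem 3.* Let $H$ be a connected bipartite trivalent graph with $2\ell-2$ vertices, with multiple edges allowed. Orient all edges from one vertex class to the other. For $k\in\{0,\dots,5\}^{E(H)}$ put $H_k=H(\prod_e t_e^{k_e}u_e)$.

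The $sl_2$ weight of $H_k$ is zero, because every vertex needs an edge of weight $0$, where $u$ vanishes. The $sl_3$ weight is
$$\sum_y w_y\prod_e u(y_e)\,e^{k_ey_e},$$
summed over assignments of roots. By König's theorem we can colour the edges properly with three roots summing to zero, and this gives a $y$ with $w_y\ne0$. Since there are six roots, the functions $k\mapsto\prod_e e^{k_ey_e}$ are linearly independent by the Vandermonde determinant. So some $H_k$ has nonzero $sl_3$ weight. Fix such a $k$; it can be found in time depending only on $\ell$.

Now take a constraint problem with a variable in $\{1,\dots,r\}$ at each vertex of $H$ and a set of allowed pairs for each edge. Build a Seifert surface with one standard handle for each triple $(v,i,e)$, where $v$ is a vertex, $1\le i\le r$, and $e$ is an edge at $v$. Clasp the second bands of $(v,i,e)$ and $(w,j,e)$ when $e=vw$ and $(i,j)$ is allowed.

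The Seifert matrix is $\left(\begin{smallmatrix}0&I\\0&A\end{smallmatrix}\right)$, where $A$ records the clasps. Thus $\Delta=1$, and by (2) the meridians of the first bands have linking matrix $\pm uA$.

Let $Y_{v,i}$ be a Y-clasper whose leaves are the meridians of the first bands of the three handles $(v,i,e)$. Wind its edges so that the linking numbers belonging to $e$ acquire the factor $t^{k_e}$. For a set $U$ of vertices, let $K_U$ be obtained by surgery on all $Y_{v,i}$ with $v\in U$. Each surgery is a Borromean move on three bands. So $K_U$ is a knot in $S^3$ with $\Delta=1$, and it has an explicit diagram of size $(\ell r)^{O(1)}$.

The sum $\sum_U(-1)^{|U|}K_U$ is a signed sum of alternating sums, one for each set of claspers containing some $Y_{v,i}$ for every $v$. Sets of more than $2\ell-2$ claspers do not contribute at $\ell$ loops. The clasper formula gives
$$\sum_U(-1)^{|U|}Z_\ell(K_U)=\pm\,\#\{\text{solutions}\}\cdot H_k.\tag{3}$$
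The same equation holds for $Z^w_\ell$, and the corresponding sums with fewer loops vanish.

Part 1) Take $r=1$ and allow everything. By (3), the connected sum of the $K_U$ with $|U|$ even and the one with $|U|$ odd are as required.

Part 2) Unless the exponential time hypothesis fails, constraint problems on bipartite trivalent graphs with $m$ edges cannot be solved in time $f(m)r^{o(m/\log m)}$ [Ma, KMPS]. Applying (3) to each component, where $m=3\ell-3$, would solve them within that time. □

## 4 Comb diagrams: A local version of θ

We recall the definition from [BV4]. Draw $K$ as a long knot with both ends and all crossings pointing up. A crossing is a triple $c=(s,i,j)$ of its sign and its incoming over and under edges. Write $i^+$ for the edge after $i$, and $\varphi_k$ for the rotation number of the edge $k$. Put
$$(g_{\alpha\beta})=\Big(I-\sum_c\big(T^sE_{i,i^+}+(1-T^s)E_{i,j^+}+E_{j,j^+}\big)\Big)^{-1}.$$
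Let $T_3=T_1T_2$ and $T_\nu=e^{h_\nu}$. A subscript $\nu$ on $g$, $\Delta$ or $u$ means evaluation at $T_\nu$. Define
$$\begin{aligned}F_1(c)={}&s\big[\tfrac12-g_{3ii}+T_2^sg_{1ii}g_{2ji}-T_2^sg_{3jj}g_{2ji}-(T_2^s-1)g_{3ii}g_{2ji}+(T_3^s-1)g_{2ji}g_{3ji}\\&\quad-g_{1ii}g_{2jj}+2g_{3ii}g_{2jj}+g_{1ii}g_{3jj}-g_{2ii}g_{3jj}\big]\\&+\frac{s}{T_2^s-1}\big[(T_1^s-1)T_2^s(g_{3jj}g_{1ji}-g_{2jj}g_{1ji}+T_2^sg_{1ji}g_{2ji})\\&\quad+(T_3^s-1)g_{3ji}\big(1-T_2^sg_{1ii}+g_{2ij}+(T_2^s-2)g_{2jj}-(T_1^s-1)(T_2^s+1)g_{1ji}\big)\big],\\F_2(c_0,c_1)={}&\frac{s_1(T_1^{s_0}-1)(T_3^{s_1}-1)g_{1j_1i_0}g_{3j_0i_1}}{T_2^{s_1}-1}\big(T_2^{s_0}g_{2i_1i_0}+g_{2j_1j_0}-T_2^{s_0}g_{2j_1i_0}-g_{2i_1j_0}\big),\\\theta_0={}&\sum_cF_1(c)+\sum_{c_0,c_1}F_2(c_0,c_1)+\sum_k\varphi_k(g_{3kk}-\tfrac12).\end{aligned}$$
The main theorem of [BV4] says that $\theta=\Delta_1\Delta_2\Delta_3\theta_0$ is a knot invariant with values in $\mathbb Z[T_1^{\pm1},T_2^{\pm1}]$.

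Until Section 5.3 we need only the shape of this formula. Each term involves at most two crossings and at most one entry of each $g_\nu$. A term with two crossings contains an entry in each direction between them.

The row $w=g_{\alpha,\cdot}$ is the *flow* that starts at zero, has a unit source at $\alpha$, and obeys
$$w_{i^+}=T^sw_i,\qquad w_{j^+}=w_j+(1-T^s)w_i.\tag{4}$$
We may regard $\alpha,\beta$ as points of the diagram and distribute the rotation term over the cups and caps.

**Lemma 2.** *There is a linear map $\lambda$ from connected diagrams to $\mathbb Q[[h_1,h_2]]$ with $\theta_0(K)=\lambda(Z^w(K))$. Each Taylor coefficient of $\lambda$ vanishes on diagrams of large degree.*

*Proof.* In a connected sum nothing flows from the second summand to the first, and $g$ is unchanged within each summand. So $\theta_0$ is additive.

At $T=1$ the matrix defining $g$ does not see which strands are on top. Expand its inverse in a geometric series about $T=1$. Each Taylor coefficient of $(T_2-1)\theta_0$ is then a sum of terms depending on boundedly many crossings, so it has finite type. Hence so do the coefficients of $\theta_0$.

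A finite type invariant is a polynomial in the coordinates of $Z^w$. If it is additive, then evaluating on $K\#\cdots\#K$ shows that it equals the linear part of that polynomial. □

Next we consider flows on bands. Orient a band so that its right edge runs forward and its left edge backward. Let $w^+,w^-$ be the flows on these edges, and call $J=w^+-w^-$ the *net flow*. Put $\eta=T^{-1}-1$. Applying (4) at the four crossings that make up a band crossing of sign $s$ gives:

> The flows on the upper band come out unchanged. Both $w^+$ and $w^-$ on the lower band increase by $s\eta J$, where $J$ is the net flow of the upper band.

So net flows are constant along bands away from the source. No flow circulates inside a band crossing. Up to a constant, an entry of $g$ with an index inside one is therefore a combination of entries with that index just outside, with coefficients depending only on that band crossing.

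Fix $m\ge2$ and integers $a_1,\dots,a_m$. A *comb* is a long knot running from right to left with $4m$ upward fingers, numbered from the right and grouped into $m$ blocks of four. Let $\tau$ be a string link on $4m$ strands with zero linking numbers, drawn with zero writhe on every strand. Cut off the finger tips and extend the fingers by the double of $\tau$. Call this the *lower part*.

Each block $e$ is now closed in one of two ways. The first is by four caps. The second is by a *handle*: two bands join fingers $1$ to $3$ and $2$ to $4$, each has $a_e$ curls, and the first passes once under the second. Let $K(\tau,U)$ be the knot with handles on the blocks in $U$, and put
$$\mathcal I(\tau)=\sum_{U\subset\{1,\dots,m\}}(-1)^{m-|U|}\,\theta_0(K(\tau,U)).$$

**Lemma 3.**

1. *$\mathcal I(\tau)$ is a linear combination, with coefficients in $\mathbb Q(T_1,T_2)$ independent of the $a_e$, of products*
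$$\prod_{e=1}^m\frac{a_e^{j_e}}{\prod_{\nu\in N_e}(1+a_e^2u_\nu)},$$
*where the $N_e$ are disjoint nonempty subsets of $\{1,2,3\}$ and $0\le j_e\le|N_e|$.*
2. *$\mathcal I$ extends to a finite type invariant of string links of degree at most $8$.*

*Proof.* A flow on the lower part is determined by its source and the net flows $J_b$ at the tips, as one sees by integrating along the comb and up the fingers. For a source $\alpha$ in the lower part, write it as $w^\alpha+\sum_bJ_bX_b$. Here $w^\alpha$ has zero net flows at the tips, and the $X_b$ have no source.

Let $P_b(\alpha)$ be the value of $w^\alpha$ at tip $b$. Because the linking numbers and writhes vanish, at tip $b$ we have
$$w_b^+=P_b-\sum_{c<b}J_c,\qquad w_b^-=w_b^+-J_b.$$

Caps force $J=0$ on their block. A handle with $a$ curls forces $J_3=-J_1$ and $J_4=-J_2$, together with $w_3^-=w_1^++\eta(aJ_1+J_2)$ and $w_4^-=w_2^++\eta aJ_2$. In both cases the net flows of a block sum to zero. So the blocks decouple, and a handle gives
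$$\begin{pmatrix}\eta a&T^{-1}\\-1&\eta a\end{pmatrix}\begin{pmatrix}J_1\\J_2\end{pmatrix}=\begin{pmatrix}P_3-P_1\\P_4-P_2\end{pmatrix},\tag{5}$$
with determinant $T^{-1}(1+a^2u)$. Hence for $\alpha,\beta$ in the lower part
$$g_{\alpha\beta}=w^\alpha(\beta)+\sum_{b,c}P_b(\alpha)\,\mathcal G_{bc}\,X_c(\beta).\tag{6}$$
The matrix $\mathcal G$ is block diagonal and independent of $\tau$. A capped block is zero. The entries of a handle block are $\mathbb Q(T)$-multiples of $1/(1+a_e^2u)$ or $a_e/(1+a_e^2u)$.

The flow that a source in the lower part induces in the closure of block $e$ does not depend on the other closures. Now put the source in the closure of block $e$. Earlier blocks carry no flow. On later blocks the four values $P_b$ are in effect all equal to $1$, so their net flows vanish by (5). Thus the flow in the lower part and in the closure of $e$ again depends on no other closure.

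It follows that terms of $\theta_0$ involving two different closures vanish, and a term involving one closure depends on no other. As $m\ge2$, these terms cancel in $\mathcal I$.

By (6), the remaining terms add up to a polynomial $Q_\tau(\mathcal G(T_1),\mathcal G(T_2),\mathcal G(T_3))$ that is affine in each argument. The alternating sum over $U$ keeps exactly the monomials that involve every block. This proves part 1.

For part 2, let $\tau$ be arbitrary. Let $\beta_\tau$ be the product, in a fixed order, of powers of the standard pure braid generators and of curls that cancels the linking numbers and writhes of $\tau$. Then $\mathcal I(\tau\beta_\tau)$ is an invariant of $\tau$.

Mark nine crossings of $\tau$. We can draw $\beta_\tau$ with nine partner crossings so that changing a marked crossing together with its partner preserves this description. The matrix $\mathcal G$ stays fixed under these changes.

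By the rule for band crossings, each of $w^\alpha(\beta)$, $P_b(\alpha)$ and $X_c(\beta)$ is a sum of terms depending on at most one band crossing besides those containing $\alpha$ and $\beta$. So each term of $Q_\tau$ depends on at most $2+3\cdot2=8$ band crossings. The alternating sum over the nine changes therefore vanishes. □

## 5 Connection to the two-loop polynomial

We prove Theorem 2 by determining $\lambda$. Its shape follows from Lemma 3, up to four rational functions, and these are fixed by torus knots.

### 5.1 Two or more loops

**Proposition 1.** *The map $\lambda$ vanishes on diagrams with three or more loops. There is a $\kappa\in\mathbb Q(T_1,T_2)$ with $\lambda(Z_2(K))=\kappa\,\Theta_K/(\Delta_1\Delta_2\Delta_3)$ for all $K$, where $\Theta_K$ is evaluated at $(T_1,T_2,T_3^{-1})$.*

*Proof.* Let $\ell\ge2$. An IHX relation next to an edge that joins a vertex to itself removes that self-loop. So it is enough to consider graphs $\Gamma$ without self-loops.

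Let $\mathfrak a$ be the ideal spanned by the monomials involving at least two different edges. Modulo vertex relations it contains all monomials of degree at least two, since $x_e^2=x_e(\pm x_{e'}\pm x_{e''})$. Diagrams with one leg vanish [V]. So it is enough to find $\lambda(\Gamma(\psi))$ for $\psi\in\mathfrak a$.

*Step 1: Realization.* Choose a set $S$ of $m\ge2$ edges, with signs $\varepsilon_e$ and integers $a_e$ for $e\in S$. Cut these edges. This leaves connected unitrivalent graphs, each of degree at least $2$, with total degree $\ell-1+m$.

Embed them as graph claspers on the trivial string link with $4m$ strands. Let the two leaves coming from $e$ be meridians of strands $1$ and $2$ of block $e$. Surgery on any subset of these claspers gives a string link with zero linking numbers. The alternating sum $\mathcal T$ of these string links is killed by finite type invariants of degree less than $\ell-1+m$ [H, CT].

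Break the inner edges of the claspers into Hopf-linked leaves. This gives $2\ell-2$ Y-claspers. Surgery on a proper subset of those coming from one graph clasper is trivial, so the clasper formula applies to $\mathcal T$.

A handle has Seifert matrix $\left(\begin{smallmatrix}a&1\\0&a\end{smallmatrix}\right)$. By (2), the two leaves on it have linking number $\pm(t^{\pm1}-1)/(1+a^2u)$, and we can choose the exponent by swapping them. Leaves on different blocks, or on a capped block, have linking number zero. Therefore
$$\pm\,\mathcal I(\mathcal T)=\lambda\Big(\Gamma\Big(\prod_{e\in S}\frac{t_e^{\varepsilon_e}-1}{1+a_e^2u_e}\Big)\Big)+\lambda(\text{diagrams with more than }\ell\text{ loops}).\tag{7}$$
Note that every $f\in x\mathbb Q[[x]]$ is uniquely of the form $(t-1)f_+(u)+(t^{-1}-1)f_-(u)$. Expanding in the $a_e$, we see that the labels in (7) span a dense subspace of the series supported on exactly the edges $S$.

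*Step 2: Many loops.* For $\ell\ge8$ the left side of (7) is zero by Lemma 3. Each Taylor coefficient of $\lambda$ vanishes for large $\ell$. By downward induction on $\ell$ it vanishes for all $\ell\ge8$. Hence so does $\lambda$.

*Step 3: The top loop order.* Now suppose that $\lambda$ vanishes on diagrams with more than $\ell$ loops. Then the right side of (7) is even in each $a_e$, so in Lemma 3 we may discard the terms with an odd $j_e$.

For even $j_e$ we have $j_e/2<|N_e|$. By partial fractions in $a_e^2$, the $e$-th factor is then a combination of the $1/(1+a_e^2u_\nu)$ with $\nu\in N_e$, with no constant term. Each Taylor coefficient of (7) is polynomial in the $a_e$, so we may compare powers of them:
$$\lambda\Big(\Gamma\Big(\prod_{e\in S}(t_e^{\varepsilon_e}-1)u_e^{k_e}\Big)\Big)=\sum_{\nu:S\hookrightarrow\{1,2,3\}}c_{\varepsilon,\nu}\prod_{e\in S}u_{\nu(e)}^{k_e}.$$
The coefficients $c_{\varepsilon,\nu}\in\mathbb Q(T_1,T_2)$ do not depend on the $k_e$.

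Call a point $y=(y_e)$ *admissible* if it has at least two nonzero coordinates, and these are of the form $\pm h_\nu$ with distinct $\nu$. The values $f_\pm(u_\nu)$ are fixed linear combinations of $f(h_\nu)$ and $f(-h_\nu)$. So on monomials with support $S$, the map $\lambda\circ\Gamma$ is a combination of evaluations at admissible points with support $S$. Inclusion and exclusion over $S$ gives
$$\lambda(\Gamma(\psi))=\sum_{y\text{ admissible}}c_y\,\psi(y)\qquad(\psi\in\mathfrak a).$$

Extend scalars to the fraction field of $\mathbb Q[[h_1,h_2]]$. The evaluations at distinct admissible points are linearly independent on $\mathfrak a$, since none of these points is a common zero of $\mathfrak a$. For a vertex relation $\rho$, the left side vanishes on $\rho\,\mathfrak a$. Hence $c_y\rho(y)=0$.

So if $c_y\ne0$, then $y$ satisfies every vertex relation. One or two of the $\pm h_\nu$ with distinct $\nu$ cannot sum to zero. Thus each endpoint of an edge in the support of $y$ meets three edges of the support. The support has at most three edges, so $\Gamma$ is the theta graph.

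By downward induction, $\lambda$ vanishes for $\ell\ge3$. For $\Gamma_\theta$, the points that remain are the twelve images of $(h_1,h_2,-h_3)$ under permutation and overall sign. Since $\Gamma_\theta(\psi)$ is invariant under these twelve symmetries, we may take all $c_y$ equal. □

### 5.2 One loop

**Proposition 2.** *There are $r_1,r_2,r_3\in\mathbb Q(T_1,T_2)$ such that for all $K$*
$$\theta_0=\kappa\frac{\Theta_K}{\Delta_1\Delta_2\Delta_3}+\sum_\nu r_\nu\frac{T_\nu\Delta'(T_\nu)}{\Delta(T_\nu)}+\mu_0(\log\Delta(e^x)),\tag{8}$$
*where $\mu_0$ is a finite $\mathbb Q(T_1,T_2)$-linear combination of the coefficients of $x^2,x^4,\dots$.*

*Proof.* By Proposition 1, $\theta_0-\kappa\Theta_K/(\Delta_1\Delta_2\Delta_3)=\mu(\log\Delta(e^x))$ for a continuous linear map $\mu$. We find $\mu$ from the twist knots $K_a$. These bound a single handle with $a$ curls on one band and one curl on the other, so $\Delta=1+au$.

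For any source, the two net flows solve a system like (5) with determinant $T^{-1}\Delta$, whose coefficients and right side have bounded degree in $T$. The remaining flows follow from the rule for band crossings. So the degrees of $\Delta g_{\alpha\beta}$, and hence of $\theta(K_a)$, are bounded independently of $a$. The same holds for $\Theta_{K_a}$ by Theorem 1.

A Laurent polynomial of bounded degree is a fixed linear function of finitely many of its Taylor coefficients. Here those are finite type invariants, so they are polynomials in $a$. It follows that $\mu(\log(1+au))$ is a polynomial in $a$ divided by $\prod_\nu(1+au_\nu)$, and it vanishes at $a=0$. By partial fractions,
$$\mu(\log(1+au))=\sum_\nu\frac{r_\nu\,a\,(T_\nu-T_\nu^{-1})}{1+au_\nu}+(\text{a polynomial in }a\text{ without constant term}).$$
Comparing powers of $a$ shows that $\mu(f)=\sum_\nu r_\nu f'(h_\nu)$ for $f=u^k$, for all but finitely many $k$. This gives (8). □

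### 5.3 Torus knots

Let $K_n$ be the closure of the positive braid $\sigma_1^n$, with $n$ odd. Evaluate $T_1,T_2$ at generic complex numbers and let $n\to\infty$. Record the region by the signs $s_\nu$ of $\log|T_\nu|$.

**Lemma 4.** *In each of the regions $(+,+,+)$, $(-,+,+)$, $(-,+,-)$ and $(+,-,+)$ we have $\theta_0(K_n)=n/2+O(1)$.*

*Proof.* Close the braid on the right and number the crossings $0,\dots,n-1$. At each crossing $i$ is the left incoming edge and $j$ is the right one. Put $q=-T$. The transfer matrix $R$ of one crossing satisfies
$$R=\begin{pmatrix}1-T&T\\1&0\end{pmatrix},\qquad(1+T)R^d=\Pi_0+q^d\Pi_1,\qquad\Pi_0=\begin{pmatrix}1&T\\1&T\end{pmatrix},\quad\Pi_1=\begin{pmatrix}T&-T\\-1&1\end{pmatrix}.$$
Let $d=b-a$, and write $[d\ge0]$ for the indicator. The block of $g$ from crossing $a$ to crossing $b$ is $[d\ge0]R^d+\frac{1+T}{1+T^n}R^{n-a}E_{22}R^b$. Multiplied by $1+T$, it equals
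$$\Big([d\ge0]+\frac T{1+T^n}\Big)\Pi_0+\Big([d\ge0]-\frac{T^n}{1+T^n}\Big)q^d\Pi_1+\frac{q^b\,\Pi_0E_{22}\Pi_1-T^nq^{-a}\,\Pi_1E_{22}\Pi_0}{1+T^n}.$$
All entries are uniformly bounded, and the last term decays exponentially away from the ends of the braid.

Since $(1,-1)\Pi_0=0$ and $\Pi_0(T,-1)^T=0$, the last factor of $F_2$, with $c_0=b$ and $c_1=a$, is exactly
$$(1+T_2)\,q_2^d\,\big([d\ge0]-T_2^n/(1+T_2^n)\big).$$
This decays exponentially in $\min(|d|,n-|d|)$. Hence $\theta_0(K_n)=n(\bar F_1+\bar F_2)+O(1)$, where $\bar F_1$ and $\bar F_2=\sum_{d\in\mathbb Z}F_2$ are computed from the limiting values below. Here $G(d)$ is the entry of $g$ from edge $j$ at $a$ to edge $i$ at $a+d$.

| | $\lvert T\rvert>1$ | $\lvert T\rvert<1$ |
|---|---|---|
| $(1+T)(g_{ii},g_{ji},g_{ij},g_{jj})$ | $(1,\,1,\,T,\,T)$ | $(1+2T,\ T,\ T^2,\ 1+T+T^2)$ |
| $(1+T)G(d)$ for $d\ge0$ | $1$ | $1+T-q^d$ |
| $(1+T)G(d)$ for $d<0$ | $q^d$ | $T$ |

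For the rest of this proof write $x,y,z$ for $T_1,T_2,T_3$, and put $\alpha=\frac1{1+x}$, $\gamma=\frac1{1+z}$ and $k=\frac{z-1}{y-1}$. Then
$$\bar F_2=k(x-1)(1+y)\sum_d(-y)^d\big([d\ge0]-[\,|y|>1]\big)\,G_1(d)\,G_3(-d).$$
Summing the geometric series gives:

| region | $\bar F_2$ |
|---|---|
| $(+,+,+)$ | $-(x-1)(y+1)\alpha\gamma/(y-1)$ |
| $(-,+,+)$ | $kx(x-1)\alpha\gamma$ |
| $(-,+,-)$ | $kx(xz-2z-1)\alpha\gamma$ |
| $(+,-,+)$ | $kx(y+1)\alpha\gamma$ |

Next put $A=g_{1ii}+(k-1)g_{1ji}$ and $B=yg_{1ii}+(x-1)(y+1)g_{1ji}$. Regrouping $F_1$ at $s=1$ gives
$$\begin{aligned}F_1=\tfrac12&+A(yg_{2ji}-g_{2jj})+g_{3ii}(2g_{2jj}-(y-1)g_{2ji}-1)+g_{3jj}(A-g_{2ii}-yg_{2ji})\\&+kg_{3ji}\big(1+(y-1)g_{2ji}+g_{2ij}+(y-2)g_{2jj}-B\big).\end{aligned}$$
Substituting the limiting values of $g_2$, we get
$$\bar F_1-\tfrac12=\begin{cases}g_{3jj}(A-1)+kg_{3ji}(y-B)&|y|>1,\\-A+(1+y)g_{3ii}+g_{3jj}(A-1-y)+kg_{3ji}(y^2-1-B)&|y|<1.\end{cases}$$
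For $|x|>1$ we have $A=k\alpha$ and $B=(z+x-1)\alpha$. For $|x|<1$ we have $A=1+kx\alpha$ and $y-B=x(1-x-z)\alpha$. Inserting these and the limiting values of $g_3$ gives $\bar F_1-\frac12=-\bar F_2$ in each of the four regions. □

*Proof of Theorem 2.* By [O1, §2], with $t_1t_2t_3=1$,
$$\frac{\Theta_{K_n}}{\Delta(t_1)\Delta(t_2)\Delta(t_3)}=\frac{\sum_i\Big(\frac{n-1}2(t_i^n+t_i^{-n})-\frac{t_i^{n-1}-t_i^{1-n}}{t_i-t_i^{-1}}\Big)}{2+\sum_i(t_i^n+t_i^{-n})}=\frac n2+O(1).$$
Since $\Delta(e^x)=\cosh(nx/2)/\cosh(x/2)$, we also have $T_\nu\Delta'(T_\nu)/\Delta(T_\nu)=s_\nu n/2+O(1)$.

The coefficient of $x^{2k}$ in $\log\Delta(e^x)$ is a nonzero multiple of $n^{2k}-1$. If $\mu_0$ were nonzero, the last term of (8) would grow at least quadratically in $n$, while all other terms are $O(n)$. So $\mu_0=0$.

Lemma 4 now gives $\kappa+s_1r_1+s_2r_2+s_3r_3=1$ for each of the four sign patterns. These are identities of rational functions, since each holds at generic points of an open set. Their only solution is $r_1=r_2=r_3=0$ and $\kappa=1$. □

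## 6 Summary and outlook

The pair $(\Delta,\theta)$ is exactly the part of the Kontsevich integral with at most two loops. Every further loop order gives new knot polynomials, for every simple Lie algebra, that are computable in polynomial time and have degree bounded in terms of the genus.

Two questions remain open here. First, the exponent of the running time lies between $\ell/\log\ell$ and $\ell$, up to constants and assuming the exponential time hypothesis. The gap is inherited from the lower bound for sparse constraint problems. Second, the expression (1) is not unique. Its images $Z_\ell^{\mathfrak g}$ and $\Theta_K$ are canonical and can be compared in polynomial time, but for general $\ell$ we have no test for whether two such expressions agree modulo IHX. Formulas for three or more loops that are as fast in practice as the one for $\theta$ would also be valuable.
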